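# YOSHIDA'S LIFTING, HEEGNER CYCLES AND SELMER GROUPS OF RANKIN–SELBERG PRODUCTS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. Let $f,g$ be newforms of the same even weight, with trivial character and arbitrary levels, such that $\mathrm{Hom}(V_g,V_f)$ is an absolutely irreducible $p$-adic Galois representation. We prove that its Bloch–Kato Selmer group vanishes whenever the Euler factor at $p$ of $L(s,f\times g)$ is finite at $s=0$. For $p$ prime to the levels this only asks that $a_p(f)\neq a_p(g)$. The motive has no critical values. The proof attaches to a Selmer class a Siegel modular form of degree 2 with the Hecke eigenvalues of a Yoshida lifting, and shows that a nonzero class would produce Fourier coefficients which no such form can have.

## INTRODUCTION

Böcherer and Schulze-Pillot [7] attach to a pair $f,g$ of newforms a nonzero vector valued Siegel modular form of degree 2, one for each suitable set of primes of odd cardinality. Their nonvanishing proof comes down to the theorem of Ogg and Shahidi [30] that $L(1,f\times g)\ne0$. The conjecture of Bloch and Kato [5] gives this fact an arithmetic meaning: every de Rham extension of the Galois representation $V_g$ by $V_f$ should split.

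For $f=g$ this is the vanishing of the adjoint Selmer group, which goes back to Flach [12] and Wiles and is now known in great generality [26, 1]. For distinct weights the value at $s=1$ is critical, and the Euler system of Beilinson–Flach elements applies [19]. Yoshida's lifting has been used in the critical case to construct torsion Selmer classes [6]. For distinct forms of equal weight there is no critical value. The Euler system then needs the nonvanishing of a $p$-adic regulator or of a noncritical $p$-adic $L$-value [22], which is not known in general.

In this article we treat equal weights by a different method. A Selmer class $\xi$ defines a pairing of Cassels–Tate type (cf. [24]) between the Heegner cycles of $f$ and those of $g$. Up to local corrections, its values are the Fourier coefficients of a Siegel modular form, which one may regard as a Yoshida lifting for the empty set of primes. As in [7], the behaviour of the standard $L$-function at $s=1$ is decisive. It forces the form to come from a definite quaternion algebra, and so the pairing vanishes. On the other hand, Kolyvagin's derivative of the pairing is a local expression in $\xi$, much as in the reciprocity laws of Bertolini and Darmon. To conclude that $\xi=0$ we prove that Heegner cycles of any even weight have nonzero $p$-adic Abel–Jacobi images for every $p$.

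The result, Theorem 6.1, is as follows. Suppose that $g$ is not a twist of $f$ and that the two forms do not have complex multiplication by the same field. Then a de Rham extension of $V_g$ by $V_f$ splits as soon as its Weil–Deligne representation at $p$ splits. That condition is automatic unless the Euler factor at $p$ has a pole at $s=0$. There is no hypothesis on the levels, on ordinarity or on the residual representations, and $p$ may be 2 or divide the levels. At the exceptional primes $p$ we obtain a bound for the Selmer group, but not its vanishing.

## 1. A pairing on CM cycles

Let $f,g$ be newforms of even weight $k\ge2$ and trivial character, and put $j=k-2$. We assume throughout that $g$ is not a twist of $f$ and that they do not have complex multiplication by the same field. Let $F/\mathbf Q_p$ be a finite extension containing their coefficients, with ring of integers $O$. We enlarge $F$ when convenient and identify $\bar F$ with $\mathbf C$.

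We normalize $V_f,V_g$ to have cyclotomic determinant. They are pure of weight $-1$ at every place, including $p$ (Deligne, Carayol, T. Saito). Put
$$W=\mathrm{Hom}(V_g,V_f),\qquad W'=V_f\otimes V_g\cong W^*(1).$$
Then $W$ is absolutely irreducible with Hodge–Tate weights $0,0,\pm(k-1)$, and $f\boxtimes g$ is cuspidal on $GL_4$ [29].

We use the local conditions $H^1_e\subset H^1_f\subset H^1_g$ of [5]. Global classes are always unramified almost everywhere. By purity, all classes in $H^1(\mathbf Q_r,W)$ are unramified for $r\neq p$, and $H^1_f(\mathbf Q_p,W)=H^1_g(\mathbf Q_p,W)$.

Let $N=N_0^2$, where $N_0$ is divisible by $p$ and by both levels. Choose a prime $q\equiv-1 \bmod 8N$ and put $K=\mathbf Q(\sqrt{-q})$. All primes dividing $N$ split in $K$. Finally, fix
$$\xi\in H^1(\mathbf Q,W)\quad\text{with}\quad \xi_p\in H^1_e(\mathbf Q_p,W).$$
Our aim is to show that $\xi=0$.

Let $A,B$ be de Rham representations of $G_K$, pure of weight $-1$ at every place. Their local cohomology vanishes at $v\nmid p$, and $H^1_e=H^1_g$ at $v\mid p$. Let $a,b$ be cocycles with values in $A,B$ whose classes lie in $H^1_g$ above $p$. We form cup products by means of a given equivariant map $A\otimes B\to W'$.

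A *trivialization* is a $W'$-valued 1-cochain $c$ with $dc=a\cup b$. For $v\nmid p$ we have $a=dt_v$ on $G_{K_v}$ with a unique $t_v\in A$, and we put $c_v=t_v\cup b$. For $v\mid p$ write $a=dt$ with $t\in A\otimes B_{dR}$. We call a local trivialization $c$ *de Rham* if $c-t\cup b$ is a coboundary in $W'\otimes B_{dR}$. This does not depend on $t$.

**Lemma 1.1** *De Rham trivializations $c_v$ exist for $v\mid p$. Let $\Sigma$ be a finite set of places containing those above $p$ and those where the data ramify. Choose a 2-cochain $\eta$ on $G_{K,\Sigma}$ with values in $F(1)$ and $d\eta=a\cup b\cup\xi$. Then*
$$h(a,b)=\sum_{v\in\Sigma}\mathrm{inv}_v(c_v\cup\xi-\eta)\tag{1.1}$$
*is independent of the choices. It is linear in the classes of $a$ and $b$ and in the map $A\otimes B\to W'$. It is functorial in $A,B$ and unchanged by complex conjugation of the data. If there is a global trivialization $c$ which is de Rham above $p$, then*
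$$h(a,b)=-\sum_{v\nmid p}\mathrm{inv}_v\big((c-c_v)\cup\xi\big).\tag{1.2}$$

*Proof.* Let $v\mid p$ and $B_e=B_{cris}^{\varphi=1}$. Write $a=dt^e=dt^+$ over $B_e$ and $B_{dR}^+$, and $b=du$ over $B_{dR}$. Decompose the image of $(t^e-t^+)\otimes u$ as $w^e-w^+$ according to $B_{dR}=B_e+B_{dR}^+$. Then
$$t^e\cup b-dw^e=t^+\cup b-dw^+.$$
This cochain takes values in $W'$, since $B_e\cap B^+_{dR}=\mathbf Q_p$, and it is a de Rham trivialization. Two such differ by a class in $H^1_g(K_v,W')$, which is orthogonal to $\xi$ by [5, Prop. 3.8].

The cochain $\eta$ exists because $G_{K,\Sigma}$ has $p$-cohomological dimension 2. Its choice is immaterial by the reciprocity law. Places at which everything is unramified contribute zero.

If $a$ changes by $d\alpha$, add $\alpha\cup b$ to each $c_v$ and $\alpha\cup b\cup\xi$ to $\eta$. If $b$ changes by $d\beta$, subtract $a\cup\beta$ and $a\cup\beta\cup\xi$. If $\xi$ changes by $dw$, add $a\cup b\cup w$ to $\eta$. In each case the summands change by coboundaries. The formal properties follow, the one about conjugation because $\xi$ is defined over $\mathbf Q$. For (1.2) take $\eta=c\cup\xi$. □

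Let $C/\mathbf Q$ be the affine modular curve of full level $N$, with universal elliptic curve $E$. Put
$$\mathcal V=\mathrm{Sym}^j(V_pE)(-j/2)\otimes F,\qquad \mathcal L=\mathcal V\boxtimes\mathcal V .$$
Fix Hecke and Galois equivariant surjections of $H^1(\bar C,\mathcal V(1))$ onto $V_f$ and $V_g$ which factor through the trace to $\Gamma_0(N)$. Composing with traces, we may replace $N$ by a power.

Let $D$ be a finite Galois stable set of CM points, and put $C'=C\setminus D$ and $\mathcal V_D=\bigoplus_{P\in D}\mathcal V_P$. Pushing out the residue sequence of $H^1(\bar C',\mathcal V(1))$ gives de Rham extensions
$$0\to V_f\to M_f\to\mathcal V_D\to0,\qquad 0\to V_g\to M_g\to\mathcal V_D\to 0.$$
Choose linear sections $u_f,u_g$. Then $a=du_f$ and $b=du_g$ are cocycles in $A=\mathrm{Hom}(\mathcal V_D,V_f)$ and $B=\mathrm{Hom}(\mathcal V_D,V_g)$.

By a *CM cycle* we mean an element $z\in\mathcal V_D\otimes\mathcal V_D$. If $z$ is $G_K$-invariant, evaluation at $z$ is an equivariant map $A\otimes B\to W'$, and we write $h(z)$ for the number (1.1). It is linear in $z$ and unchanged when $D$ is enlarged.

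The complex
$$\mathcal K=[\,M_f\otimes M_g\to (M_f\otimes\mathcal V_D)\oplus(\mathcal V_D\otimes M_g)\,]$$
has $H^0=W'$ and $H^1=\mathcal V_D\otimes\mathcal V_D$.

**Lemma 1.2** *Let $G$ be a closed subgroup of $G_K$ fixing $z$.*

*(a) Trivializations over $G$, modulo coboundaries, correspond to the elements of $H^1(G,\mathcal K)$ above $z$. At $v\mid p$, a trivialization is de Rham if and only if its image in $H^1(K_v,M_f\otimes M_g)$ lies in $H^1_g$.*

*(b) There is an equivariant morphism $R\Gamma(\bar C^2\setminus D^2,\mathcal L(2))[2]\to\mathcal K$, compatible with residues along $D^2$ and with restriction to $C'^2$.*

*Proof.* (a) Associate to $c$ the cocycle of $\mathcal K$ with components $(a\cup u_g)z+c$ and $((u_f\otimes1)z,0)$. This is a map of torsors under $H^1(G,W')$, and every class above $z$ has such a representative.

If $a=dt$, the first component is cohomologous to $c-t\cup b$. The inclusion $W'\subset M_f\otimes M_g$ splits equivariantly over $B_{dR}$, which gives the criterion.

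(b) We have compatible maps $R\Gamma(\bar C',\mathcal V(1))[1]\to M_f$ and $R\Gamma(\bar C,\mathcal V(1))[1]\to[M_f\to\mathcal V_D]$, and likewise for $g$. Apply the Künneth formula and Mayer–Vietoris to $(C'\times C)\cup(C\times C')$. □

Thus a class $\beta\in H^3(C^2\setminus D^2,\mathcal L(2))$ over the fixed field of $G$, with residue $z$, determines a trivialization $c(\beta)$.

Let $U=M_2(\mathbf Q)$ with the determinant form. The Shimura variety of
$$GSpin(U)=\{(g_1,g_2):\det g_1=\det g_2\}$$
at level $N$ is the open and closed subset $Y\subset C^2$ on which the two Weil pairings agree. Let $\phi$ be a Schwartz function on $U(\mathbf A_f)^2$ invariant under the level group, and let $T$ be a positive definite rational symmetric $2\times2$ matrix. Kudla's special cycle [20], with coefficients, is
$$z(T,\phi)=\sum_{(P,Q)\in Y(\bar{\mathbf Q})}\ \sum_{x}\ \phi(x)\,\mathrm{Sym}^j(X_1x_1+X_2x_2).$$
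Here $x=(x_1,x_2)$ runs over the pairs in $\mathrm{Hom}(E_P,E_Q)\otimes\mathbf Q$ with Gram matrix $T$. The value $\phi(x)$ is read off through the level structures, and the last factor takes values in $\mathrm{Hom}(\mathcal V_P,\mathcal V_Q)=\mathcal L_{P,Q}$. So $z(T,\phi)$ is a form of degree $j$ in $X_1,X_2$ whose coefficients are $G_{\mathbf Q}$-invariant CM cycles.

We say that $T$ *belongs to* $K$ if $\mathbf Q(\sqrt{-\det T})=K$. We call $\phi$ *admissible* if its factor at every $r\nmid N$ is the characteristic function of $M_2(\mathbf Z_r)^2$, and the Gram matrix at $p$ is invertible on its support.

## 2. Siegel modular forms attached to a Selmer class

We show here that the numbers $h(z(T,\phi))$ for $T$ belonging to $K$ are Fourier coefficients of a Siegel modular form. The device of passing to a larger quadratic space and dividing by theta series is taken from Borcherds [8], Yuan–Zhang–Zhang [34] and Howard–Madapusi [14].

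**2.1 A larger Shimura variety**

Put $L=N_0M_2(\mathbf Z)$. By [27, Cor. 1.12.3], $L$ embeds primitively into an even unimodular lattice $L^\diamond$ of signature $(10,2)$. Its complement $\Lambda$ is positive definite of rank 8.

Let $X/\mathbf Q$ be the Shimura variety of $GSpin(L^\diamond_{\mathbf Q})$ whose level is hyperspecial away from $p$, and at $p$ is neat and contains that of $Y$. There is a morphism $i:Y\to X$. Let $\mathcal L^\diamond$ be the local system of harmonic tensors of degree $j$. Orthogonal projection to $U$ gives a map $i^*\mathcal L^\diamond\to\mathcal L$.

We consider Schwartz functions $\Phi$ which away from $p$ are the characteristic function of $(L^\diamond)^2$. At $p$ we require that they be supported on pairs whose projection to $U_p^2$ has invertible Gram matrix. Let $Z(T,\Phi)$ be the special cycle of codimension 2 on $X$, with the harmonic projection of $(X_1x_1+X_2x_2)^j$ as coefficient. By the condition at $p$, each branch of it meets $Y$ transversally in CM points.

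We use the following known facts.

**(X1)** One has $H^3(\bar X,\mathcal L^\diamond)=0$, and $H^2(\bar X,\mathcal L^\diamond(1))$ has only the Hodge–Tate weight 0. Indeed, in degrees below 9 the cohomology and its Hodge structure agree with $L^2$-cohomology. By [33], only Hodge types $(n,n)$ occur there in degrees below 5; cf. [4].

**(X2)** The series $\sum_T[Z(T,\Phi)]\,e(\mathrm{tr}\,T\tau)$ is a holomorphic Siegel modular form of weight $\mathrm{Sym}^j\otimes\det^6$ with values in $H^4(X(\mathbf C),\mathcal L^\diamond)$. It is the class of a theta series, so it depends equivariantly on $\Phi$ for the Weil representation $\omega$ (Funke–Millson [13]). Our $\Phi$ vanish on linearly dependent pairs, so no singular terms occur.

**(X3)** For $r\ne p$, the variety $X$ has a smooth model $\mathcal X$ over $\mathbf Z_{(r)}$. This model is finite over a Siegel moduli scheme and has a smooth compactification with relative normal crossings boundary. It carries the Kuga–Satake abelian scheme, which we take up to $p$-power isogeny.

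The special endomorphisms of this abelian scheme form positive definite $\mathbf Z[1/p]$-lattices with isometric étale realizations. The scheme of pairs with given Gram matrix and bounded denominator is finite and unramified over $\mathcal X$. Locally it is the intersection of the two Cartier divisors to which the members of the pair deform. At a supersingular point the special endomorphisms have rank 12. For all this see [2, §4], [23] and, for $r=2$, [18].

**2.2 Homologically trivial cycles**

**Proposition 2.1** *Let $Z$ be a linear combination of coefficients of the $Z(T,\Phi)$ with zero class in $H^4(\bar X,\mathcal L^\diamond(2))$. Then $z=i^*Z$ has a global trivialization $c$ which is de Rham above $p$. If $\beta\in H^3(X\setminus Z,\mathcal L^\diamond(2))$ is a class with residue $Z$ over an extension of $K$, then $c(i^*\beta)$ is the restriction of $c$.*

*Proof.* We omit the coefficients and choose $D$ with $i^{-1}Z\subset D^2$. By (X1) there is a unique $\bar\beta\in H^3(\bar X\setminus Z)$ with residue $Z$, and it is Galois invariant.

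Lemma 1.2 gives a morphism $R\Gamma(\bar X\setminus Z)\to\mathcal K[-2]$. On $H^2(\bar X\setminus Z)=H^2(\bar X)$ it is zero, by (X1) and the irreducibility of $W'$. It therefore factors uniquely through the truncation $\tau_{\ge3}$. For any Galois group $G$ we have
$$H^3\big(G,\tau_{\geq3}R\Gamma(\bar X\setminus Z)\big)=H^3(\bar X\setminus Z)^G.$$
So $\bar\beta$ defines $c$, and the last assertion holds.

The surface $Y'=Y\cap C'^2$ is affine. Hence the relative cohomology of $Y'\to X\setminus Z$ sits in an exact sequence
$$0\to H^2(\bar Y')/i^*H^2(\bar X)\to H^3(\bar X\setminus Z,\bar Y')\to H^3(\bar X\setminus Z)\to0 .$$
Up to sign, the image of $c$ in $H^1(K,M_f\otimes M_g)$ is obtained from this sequence by pulling back along $\bar\beta$ and pushing out.

The sheaf $\mathcal L^\diamond$ is a summand of a Tate twist of the cohomology of a power of the Kuga–Satake scheme. So the middle term is a summand of a twist of the relative cohomology of a morphism of varieties, and it is de Rham [3]. Now apply Lemma 1.2(a). □

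**2.3 The local terms**

Let $v\nmid p$ be a place of $K$ above $r$. Let $R$ be the ring of integers of a sufficiently large finite extension of $K_v^{ur}$, with absolute Galois group $I$. Since $\xi$ is unramified at $v$, the form $\mathrm{inv}_v(\,\cdot\cup\xi)$ on $H^1(K_v,W')$ is induced by a linear form $\langle\,\cdot\,,\xi\rangle_v$ on $H^1(I,W')$.

Choose a regular semistable model over $R$ of the compactification of $C$ which dominates the Katz–Mazur model [17] and agrees with it over its smooth locus. Let $\mathcal C$ be the complement of the cusps. Let $\mathcal C^\circ$ be $\mathcal C$ if $r\nmid N$, and the union of the generic fibre and the ordinary locus if $r\mid N$. Then $\mathcal C^\circ$ is smooth and meets no proper component of the special fibre $\mathcal C_s$.

The only singularities of $\mathcal C^2$ are ordinary double points at pairs of nodes. Blowing them up gives a regular scheme $\mathcal Y$.

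We consider closed subsets $\mathcal D\subset\mathcal Y$ whose generic fibre is a finite set of pairs of CM points. We call $\mathcal D$ *good* if its special fibre is a finite subset of $(\mathcal C^\circ)^2$.

**Lemma 2.2** *There is a linear form $\lambda_v$ on $\varinjlim_{\mathcal D}H^4_{\mathcal D}(\mathcal Y,\mathcal L(2))$ which vanishes on classes with good support and satisfies*
$$\lambda_v(\partial\beta)=\langle c(\beta)-c_v,\xi\rangle_v\quad\text{for all }\beta\in H^3(\mathcal Y\setminus\mathcal D,\mathcal L(2)).$$

*Proof.* The cusps are disjoint sections in the smooth locus, and $\mathcal V$ is tame along them. So $\mathcal C$ and $\mathcal C^2$ have the cohomology of their special fibres.

The group $H^2(\mathcal C_s,\mathcal V(1))$ is a sum over the proper components and has weight 0. The group $H^1(I,V_f)=(V_f)_I(-1)$ has weights at least 1. Hence the natural map from the first to the second is zero, and the same holds for $g$. By the Künneth formula,
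$$H^3(\mathcal C^2,\mathcal L(2))\to H^1(I,W')\quad\text{is zero.}\tag{2.1}$$
The exceptional fibres of $\mathcal Y\to\mathcal C^2$ are quadric surfaces and have no odd cohomology. Thus $H^3(\mathcal C^2)\to H^3(\mathcal Y)$ is onto, and (2.1) holds for $\mathcal Y$ as well. The formula in the lemma therefore defines $\lambda_v$ on the classes $\partial\beta$. We extend it linearly in any way.

Let $\gamma$ have good support. We may work on $\mathcal C^2$. Extending $R$ changes neither the cohomology of $\mathcal C^2$ nor the validity of (2.1). So we may assume that the points involved are sections of $\mathcal C^\circ$ and that $I$ acts trivially on their stalks.

By purity on $(\mathcal C^\circ)^2$, the class $\gamma$ is determined by its generic fibre. It is therefore a sum of exterior products $e\times e'$, with $e\in H^2_P(\mathcal C,\mathcal V(1))$ and $e'\in H^2_Q(\mathcal C,\mathcal V(1))$.

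Since $P$ meets no proper component, $e$ is the residue of some $\tilde e\in H^1(\mathcal C\setminus P,\mathcal V(1))$. Then $\beta_0=\tilde e\times e'$ has residue $e\times e'$. Its class in $H^1(I,\mathcal K)$ has the components $0$ and $(\tilde e\otimes e',0)$. In other words $c(\beta_0)=t\cup b$, where $t$ comes from the $I$-equivariant splitting $e\mapsto\tilde e$. Since $b$ is a coboundary on $I$, this agrees with $c_v$. Together with (2.1) this gives $\lambda_v(\gamma)=0$. □

Let $\mathcal Y'$ be the normalization of the closure of the graph of $i$ in $\mathcal Y\times\mathcal X_R$. Over $Y$, the rational Tate module of the Kuga–Satake scheme is a sum of copies of those of the two elliptic curves. So it has good reduction whenever they do, and $\mathcal Y'\to\mathcal Y$ is proper by the valuative criterion.

As $\mathcal Y$ is regular, its dualizing complex is $F(2)[4]$ by absolute purity. The fundamental class of $\mathcal Y'$ therefore gives a push-forward in cohomology with supports, which is the identity on the generic fibre $Y$.

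By (X3), $Z(T,\Phi)$ extends to a class with supports on $\mathcal X_R$. On each branch we take the product of the two divisor classes with the coefficient. We pull this class back to $\mathcal Y'$, push it forward to $\mathcal Y$, and apply $\lambda_v$. Call the result $\lambda_v(Z(T,\Phi))$.

Write $\mu\mapsto\mu'$ for the glueing isomorphism $(L^*/L)[1/p]^2\cong(\Lambda^*/\Lambda)[1/p]^2$. Let $\Phi_p=\phi_p\otimes\phi_p'$. Let $\phi_\mu$ be the product of $\phi_p$ with the characteristic function of $\mu+L^2$ away from $p$.

**Lemma 2.3** *There are forms $\lambda_v(T,\phi_\mu)$ in $X_1,X_2$, independent of $\phi'_p$, such that*
$$\lambda_v(Z(T,\Phi))=\sum_\mu\ \sum_{y\in\mu'+\Lambda[1/p]^2}\phi'_p(y)\,\lambda_v\big(T-\mathrm{Gram}(y),\phi_\mu\big),\tag{2.2}$$
*where only positive definite arguments occur. One has $\lambda_v(T,\phi_\mu)=0$ if $v\nmid N$ or if $T$ belongs to $K$. The same formula expresses $i^*Z(T,\Phi)$ in terms of the cycles $z(\,\cdot\,,\phi_\mu)$.*

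*Proof.* The elements of $\Lambda$ are special endomorphisms over $Y$, and they extend to the normal scheme $\mathcal Y'$. A pair of special endomorphisms at a point of $\mathcal Y'$ is thus uniquely $x+y$, with $y\in\Lambda^*[1/p]^2$ and $x$ orthogonal to $\Lambda$. The Gram matrix of $x$ is invertible by the condition at $p$, hence positive definite.

Changing $y$ by an element of $\Lambda[1/p]^2$ does not change the two deformation loci in $\mathcal Y'$. These are Cartier divisors, since $x_1,x_2\neq0$. It does not change the coefficient in $\mathcal L$ either. Shrinking the level of $X$ at $p$ replaces $\mathcal X$ by a finite étale cover to which $\mathcal Y'$ lifts. This gives (2.2) and its analogue on the generic fibre.

It remains to locate the support of the term in which $x$ has Gram matrix $T$. At a point of its special fibre, $\mathrm{Hom}(V_pE_1,V_pE_2)$ contains a nondegenerate plane fixed by an open subgroup of the Galois group. By Igusa's monodromy theorem both curves have constant $j$-invariant. They are either both ordinary or both supersingular. If $r\nmid N$, it follows that the support is good.

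Let $r\mid N$ and suppose that both curves are supersingular. By (X3), the special endomorphisms orthogonal to $\Lambda$ span a positive definite quaternary space, isometric to $U$ at all primes other than $r$. Such a space is anisotropic at $r$. It cannot represent a $T$ belonging to $K$, because $r$ splits in $K$. So for these $T$ the support is again good. □

**2.4 Modularity**

Let $\mathbf P$ be the Siegel parabolic of $Sp_2$. We regard Siegel modular forms as functions on $Sp_2(\mathbf Q)\backslash Sp_2(\mathbf A)$.

**Theorem 2.4** *For admissible $\phi$ there is a holomorphic Siegel modular form $\Theta(\phi)$ of weight $\mathrm{Sym}^j\otimes\det^2$ whose Fourier coefficient at each $T$ belonging to $K$ is $h(z(T,\phi))$. It is invariant under $Sp_2(\mathbf Z_r)$ for $r\nmid N$. Its translate by $\kappa\in\mathbf P(\hat{\mathbf Z})$ has these properties for $\omega(\kappa)\phi$.*

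*Proof.* After replacing $N$ by a power, $\phi$ is a linear combination of functions $\phi_\mu$. Put
$$\tilde h(Z)=h(i^*Z)+\sum_{v\nmid p}\lambda_v(Z).$$
This is a finite sum by Lemma 2.3.

Suppose that $Z$ is homologically trivial. By (X3) we have $H^4(\mathcal X_R,\mathcal L^\diamond(2))=H^4(\bar X,\mathcal L^\diamond(2))$. So the integral class of $Z$ is the residue of a class $\beta$ on the complement of its support. Proposition 2.1 and Lemma 2.2 give $\lambda_v(Z)=\mathrm{inv}_v((c-c_v)\cup\xi)$. By (1.2), $\tilde h(Z)=0$.

Thus $\tilde h$ is induced by a linear form on $H^4(\bar X,\mathcal L^\diamond(2))$. By (X2), $\Theta^\diamond(\Phi)=\sum_T\tilde h(Z(T,\Phi))e(\mathrm{tr}\,T\tau)$ is a modular form. Lemma 2.3 gives an identity of formal Fourier series
$$\Theta^\diamond(\phi_p\otimes\phi'_p)=\sum_\mu\Theta(\phi_\mu)\,\theta_\mu(\phi'_p).\tag{2.3}$$
Here $\theta_\mu(\phi_p')$ is the theta series of weight 4 of $\mu'+\Lambda[1/p]^2$, weighted by $\phi_p'$. The coefficients of $\Theta(\phi_\mu)$ are $h(z(T,\phi_\mu))+\sum_v\lambda_v(T,\phi_\mu)$.

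Take for $\phi'_p$ the characteristic function of $y+p^n\Lambda_p^2$ and let $n\to\infty$. At a fixed point $\tau$, the vector $(\theta_\mu(\phi'_p)(\tau))_\mu$ tends to a nonzero multiple of the basis vector belonging to the coset of $y$. So for each $\tau$ we can choose functions $\phi_p'$ which make (2.3) a square linear system with determinant nonzero at $\tau$.

By Cramer's rule, $\Theta(\phi_\mu)$ is formally a quotient of modular forms. The quotients from different systems agree, so they define a modular form that is holomorphic everywhere. Formal Fourier series supported on semidefinite matrices form an integral domain, so its expansion is $\Theta(\phi_\mu)$.

Finally, $\Theta^\diamond$ and the $\theta_\mu$ are equivariant under $\mathbf P(\mathbf Z_p)\times\prod_{r\ne p}Sp_2(\mathbf Z_r)$. The same then holds for the unique solution of (2.3). □

## 3. The key proposition

Let $\mathcal H$ be the spherical Hecke algebra of $Sp_2$ away from $N$. Let $\nu$ be its character with standard $L$-function $\zeta^{(N)}(s)L^{(N)}(s,f\times g)$. This is the system of eigenvalues of Yoshida's lifting [7, Theorem 4.1].

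**Proposition 3.1** *Let $\Theta$ be a holomorphic Siegel modular form of weight $\mathrm{Sym}^j\otimes\det^2$, invariant under $Sp_2(\mathbf Z_r)$ for $r\nmid N$, which lies in the generalized $\nu$-eigenspace of $\mathcal H$. Then its Fourier coefficients at all $T$ belonging to $K$ vanish.*

*Proof.* A nonzero constant term of $\Theta$ would show that $\nu$ is induced from a cusp form on a proper Levi subgroup. Then $1\boxplus(f\boxtimes g)$ would agree almost everywhere with an isobaric sum whose summands have degree at most 3. This contradicts the theorem of Jacquet and Shalika. So $\Theta$ is cuspidal, and we may assume that it lies in an irreducible cuspidal representation $\Pi$.

Since $L(1,f\times g)\neq0$ [30], the partial standard $L$-function of $\Pi$ has a pole at $s=1$. By Kudla and Rallis [21, Theorem 7.2.5], $\Pi$ then has a nonzero theta lift to the orthogonal group of a quaternary space $U'$ of square discriminant.

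The lowest weight module $\Pi_\infty$ is the theta lift of the harmonic polynomials of degree $j$ on a definite quaternary space (see [7, Section 1]). By the conservation relation [31], its first occurrences in two distinct Witt towers of the same discriminant have dimensions adding up to at least 12. So $U'$ cannot have signature $(2,2)$, and it is definite. Consequently $U'$ is anisotropic at some prime $r$. After changing the sign of $U'$ if necessary, $\Pi_r$ is a quotient of the Weil representation on the Schwartz space of $U_r'^2$.

This space has no nonzero $Sp_2(\mathbf Z_r)$-fixed vector. Indeed, such a vector and its Fourier transform would both be supported on pairs in the maximal lattice, which is strictly smaller than its dual. Hence $r\mid N$.

A matrix $T$ belonging to $K$ is therefore isotropic at $r$ and is not represented by $U'_r$. The corresponding twisted Jacquet module of $\Pi_r$ is zero, and so is the Fourier coefficient. □

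## 4. Hecke action and Heegner cycles

**Theorem 4.1** *If $\phi$ is admissible and $T$ belongs to $K$, then $h(z(T,\phi))=0$. The same holds for the translates of $\phi$ under the groups $GL_2(\mathbf Q_r)$, $r\nmid N$, acting on pairs.*

*Proof.* For $\gamma\in GL_2(\mathbf Q)$ the definition of the cycles gives
$$z\big(T[\gamma],\phi(\,\cdot\,\gamma^{-1})\big)(X)=z(T,\phi)(\gamma X),\qquad X={}^t(X_1,X_2).\tag{4.1}$$
This is the rule satisfied by the Fourier coefficients of a quaternary theta series with harmonic coefficients. It reduces the second assertion to the first.

Let $r\nmid N$ and $\gamma_r\in\mathbf P(\mathbf Q_r)$. Decompose $\gamma_r$ according to $\mathbf P(\mathbf A_f)=\mathbf P(\mathbf Q)\mathbf P(\hat{\mathbf Z})$. By (4.1) and Theorem 2.4, the translate of $\Theta(\phi)$ by $\gamma_r$ has the coefficient $h(z(T,\omega(\gamma_r)\phi))$ at $T$. By the Iwasawa decomposition, the coefficient of $t\,\Theta(\phi)$ at $T$ is $h(z(T,\omega(t)\phi))$ for every $t\in\mathcal H$.

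The Eichler commutation relation [28] says that $\omega(t)\phi=t'\phi$ for a spherical Hecke operator $t'$ of the orthogonal group. On Satake parameters, $t\mapsto t'$ corresponds to $SO_4(\mathbf C)\subset SO_5(\mathbf C)$. The operator $t'$ acts on cycles by Hecke correspondences of $C^2$. The extensions $M_f,M_g$ are Hecke equivariant, so the functoriality of $h$ gives
$$h(z(T,t'\phi))=\nu(t)\,h(z(T,\phi)).$$

Now choose $t$ with $\nu(t)=1$ which projects the finite dimensional space of forms of our weight and level onto the generalized $\nu$-eigenspace. Proposition 3.1, applied to $t\,\Theta(\phi)$, gives the assertion. □

The extensions $M_f$ for single points are the fibres of a lisse sheaf
$$0\to V_f\to\mathcal M_f\to\mathcal V\to0\tag{4.2}$$
on the stack $Y_0(N)$ over $\mathbf Z[1/N]$. It is obtained from the relative cohomology of the complement of the diagonal.

Fix an ideal of $O_K$ with quotient $\mathbf Z/N$. For $d$ prime to $N$, let $P_d$ be the associated Heegner point with elliptic curve $\mathbf C/(\mathbf Z+dO_K)$. It is defined over the ring class field $K[d]$.

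At a point $P$ with complex multiplication by $K$, the endomorphism $\sqrt{-q}$ is a vector in $\mathrm{Sym}^2(V_pE_P)(-1)$. Its $(j/2)$-th symmetric power $e_P\in\mathcal V_P$ spans the line fixed by $K^\times$. Pulling back (4.2) along $e_{P_d}$ gives the class of the Heegner cycle (cf. [25]),
$$y_f(d)\in H^1(K[d],V_f)=H^1(K,V_f\otimes F[\mathcal G_d]),\qquad \mathcal G_d=\mathrm{Gal}(K[d]/K).$$

**Theorem 4.2** *For every invariant bilinear form on $F[\mathcal G_d]$ one has $h(y_f(d),y_g(d))=0$.*

*Proof.* Every invariant form is a linear combination of translates of the standard one. So let $P,Q$ be two conjugates of $P_d$ over $K$, lifted to a point of $Y$. We have to show that $h(z)=0$, where $z$ is the sum of the $G_K$-conjugates of $e_P\otimes e_Q$.

Let $x$ be a basis of $\mathrm{Hom}(E_P,E_Q)$. Its Gram matrix $T$ is a primitive form belonging to $K$.

For $r\nmid N$, the pairs in $M_2(\mathbf Z_r)$ with Gram matrix $T$ which are independent modulo $r$ form one orbit under $GSpin(U)(\mathbf Z_r)$. To see this, change the basis so that the first matrix $x_1$ is invertible. Then $x_1^{-1}x_2$ is nonscalar modulo $r$, so it is determined up to conjugacy by its characteristic polynomial. Independence modulo $r$ is automatic for $r\nmid d$. For $r\mid d$ it is imposed by Möbius inversion, that is, by a combination of $GL_2(\mathbf Q_r)$-translates of the standard function.

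At $r\mid N$ take the characteristic function of a small invariant neighbourhood of the orbit of $x$ under the level group. For the resulting $\phi$, Theorem 4.1 gives $h(z(T,\phi))=0$.

The stabilizer of $x$ in $GSpin(U)$ is the torus $K^\times$. By [20, Prop. 5.4] and the theory of complex multiplication, $z(T,\phi)$ is a positive multiple of the sum of the $G_{\mathbf Q}$-conjugates of $\mathrm{Sym}^j(X_1x_1+X_2x_2)$. The coefficients of this form span all $K^\times$-equivariant maps $\mathcal V_P\to\mathcal V_Q$, and $e_P\otimes e_Q$ is one of these. So $h(z+\bar z)=0$. By Lemma 1.1, $h(\bar z)=h(z)$. □

## 5. Nonvanishing

We need a character for which the Heegner classes of $f$ and $g$ are both nonzero. Results of this kind are due to Cornut and Vatsal in weight 2 [10, 11, 32]. In higher weight they are known under restrictions on $p$; see for instance [9]. We follow the method of Cornut and Vatsal, which also underlies the nonvanishing of Yoshida's lifting modulo a prime in [15].

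Choose a lattice in $\mathcal M_f$ which is an extension of $\mathcal V^\circ=\mathrm{Sym}^j(T_pE)(-j/2)\otimes O$ by a lattice $V_f^\circ$. This makes the $y_f(d)$ integral classes, unramified outside $N$. Since $f$ does not have complex multiplication by $K$, the group $H^0(K^{ab},V_f/V_f^\circ)$ is finite. So one power $p^{c_0}$ kills the torsion in all $H^1(K[d],V_f^\circ)$.

Let $\Delta$ be the torsion subgroup of $\mathrm{Gal}(K[q^\infty]/K)$. The quotient $\Gamma$ by $\Delta$ is isomorphic to $\mathbf Z_q$.

**Theorem 5.1** *For all but finitely many characters $\chi$ of $\Gamma$ of finite order, the $\chi$-component of $y_f(q^t)$ is nonzero, where $q^t$ is the conductor of $\chi$.*

*Proof.* Let $m=p^n$. Choose a prime $\ell\nmid N$, inert in $K$, such that $\mathrm{Frob}_\ell^2$ acts trivially on $V_f^\circ/m$. The constants $c_i$ below are independent of $n$ and $\ell$.

Let $\mathcal S$ be the set of supersingular elliptic curves over $\bar{\mathbf F}_\ell$ with full level structure prime to $\ell$. By a *component* of $\mathcal S$ we mean a fibre of the Weil pairing. Each curve has a model over $\mathbf F_{\ell^2}$ with Frobenius $\pm\ell$. This Frobenius acts trivially on $\mathcal V^\circ$ and on $V^\circ_f/m$. Its action on the lattice in $\mathcal M_f$ therefore defines a function
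$$\psi:\mathcal S\to\mathrm{Hom}(\mathrm{Sym}^jO^2,V_f^\circ)/m .$$

*Step 1: if $p^c\psi$ is constant on a component, then $n\le c+c_1$.*

The geometric class $u\in H^1(\Gamma_0(N),\mathrm{Hom}(\mathrm{Sym}^jO^2,V^\circ_f))$ of (4.2) is a Künneth component of the diagonal. It corresponds to the nonzero map $H^1_c(\bar C,\mathcal V(1))\to V_f$, so it is not torsion.

Choose $M=Np^{n'}$ so large that our sheaf modulo $m$ is unramified at the cusps of $X(M)$ and $\mathcal V^\circ/m$ is constant there. We use the model of $X(M)$ over $\mathbf F_{\ell^2}$ on which all supersingular points are rational. By Ihara's theorem [16], their Frobenius classes generate its fundamental group.

The sheaf gives a homomorphism from this group to the target of $\psi$, whose values at these Frobenius classes are those of $\psi$. If $p^c\psi$ is constant, then $p^c$ times this homomorphism factors through the Galois group of the constant field. So $p^cu$ vanishes modulo $m$ on $\Gamma(M)$, and is inflated from $\Gamma_0(N)/\Gamma(M)$.

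Inflated classes have bounded order. Indeed, the groups $H^1$ and $H^2$ of an open subgroup of $\prod_{r\mid N}SL_2(\mathbf Z_r)$ with values in $\mathrm{Sym}^j\mathbf Z_p^2$ are finite. Since $u$ is not torsion, Step 1 follows.

*Step 2: a relation among Heegner points.*

Suppose that the theorem fails for infinitely many $\chi$. Let $\mu_{q^b}$ be the group of $q$-power roots of unity in $F$, where we may assume $b\geq1$. With $\chi$, all its conjugates $\chi^w$, $w\equiv1\bmod q^b$, give the component zero. Summing over them we find, for large $t$,
$$\sum_{\rho\in\Delta}\ \sum_{\sigma\in\mathrm{Gal}(K[q^t]/K[q^{t-b}])}\chi(\sigma)^{-1}\rho\sigma\,y_f(q^t)=0\quad\text{in }H^1(K[q^t],V_f).\tag{5.1}$$

Give $P_{q^t}$ the basis $(q^t\sqrt{-q},1)$ at $q$. Away from $q$, transport a fixed level structure from $P_1$. Then the vector $e_P$ has fixed coordinates $e$ at all $G_K$-conjugates of these points.

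The $\sigma$ in (5.1) are represented by $1+wq^{t-b}\sqrt{-q}$ with $w$ modulo $q^b$. This element moves the lattice at $q$ as the upper unipotent matrix $\mathbf n(w/q^b)$ does. Put
$$\Psi(s)=p^{c_0}\sum_{w\bmod q^b}\zeta^w\,\psi\big(s\,\mathbf n(w/q^b)\big)(e),$$
with a suitable primitive $q^b$-th root of unity $\zeta$. We may assume that $\zeta$ is the same for all our $\chi$. Conjugating (5.1) and evaluating at a Frobenius element above $\ell$, we obtain
$$\sum_{\rho\in\Delta}\Psi\big(\mathrm{red}(\sigma\rho P_{q^t})\big)=0\quad\text{for all }\sigma\in\mathrm{Gal}(K^{ab}/K).\tag{5.2}$$
Here the elements of $\Delta$ have been lifted to $K^{ab}$.

*Step 3: equidistribution.*

Call an element of $\mathrm{Gal}(K^{ab}/K)$ *rational* if it is the symbol of an idele with $q$-component in $K^\times\mathbf Q_q^\times$. The $\rho$ are distinct modulo rational elements. Indeed, a rational element acts on $K[q^\infty]$ as an ideal $\mathfrak a$ prime to $q$. If it has finite order, then $\mathfrak a=\bar{\mathfrak a}$. Since only $q$ ramifies in $K$, the ideal then comes from $\mathbf Q$ and acts trivially.

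Under this condition, [11, Theorem 2.9 and Cor. 2.10] says the following. At any fixed finite level and for large $t$, the tuples $(\mathrm{red}(\sigma\rho P_{q^t}))_\rho$ include all tuples of supersingular points lying on the same components as $(\mathrm{red}(\rho P_{q^t}))_\rho$.

So (5.2) shows that $\Psi$ is constant on a component $\mathcal S_1$. But $\Psi(s\,\mathbf n(q^{-b}))=\zeta^{-1}\Psi(s)$, and $\zeta-1$ is a unit. Hence $\Psi=0$ on $\mathcal S_1$.

*Step 4: conclusion.*

Regard $\sum_w\zeta^w[\mathbf n(w/q^b)\mathbf Z_q^2]$ as a formal combination of lattices. The sum of its translates under the matrices $\mathrm{diag}(x,x^{-1})$, $x\in(\mathbf Z/q^b)^\times$, is nonzero and has degree zero. It is supported on the lattices $\mathbf n(w/q)\mathbf Z_q^2$, which have index $q$ in a common lattice.

The stabilizer of that lattice in $SL_2(\mathbf Q_q)$ acts irreducibly on the degree zero $F$-combinations of its sublattices of index $q$. So the $O[SL_2(\mathbf Q_q)]$-module generated by our combination contains a fixed power of $p$ times $[\mathbf n(1/q)\mathbf Z_q^2]-[\mathbf Z_q^2]$.

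It follows that $p^{c_2}\psi(\cdot)(e)$ is invariant on $\mathcal S_1$ under $\mathbf n(1/q)$ and $SL_2(\mathbf Z_q)$, and hence under $SL_2(\mathbf Q_q)$. By strong approximation it is constant.

The translates of $e$ under the closure of $\Gamma_0(N)$ in $SL_2(\mathbf Z_p)$ span a sublattice of finite index. So $p^{c_3}\psi$ is constant on $\mathcal S_1$. For $n>c_1+c_3$ this contradicts Step 1. □

## 6. The Selmer group

**Theorem 6.1** *Let $f,g$ be newforms of the same even weight $k\ge2$, of trivial character and arbitrary levels. Assume that $g$ is not a twist of $f$ and that they do not have complex multiplication by the same field. Let $p$ be any prime and $W=\mathrm{Hom}(V_g,V_f)$. Then the map*
$$H^1_g(\mathbf Q,W)\to H^1_f(\mathbf Q_p,W)/H^1_e(\mathbf Q_p,W)=D_{cris}(W)/(1-\varphi)$$
*is injective. In particular, if the Euler factor at $p$ of $L(s,f\times g)$ is finite at $s=0$, then*
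$$H^1_f(\mathbf Q,W)=H^1_g(\mathbf Q,W)=0.$$

*Proof.* Suppose that our class $\xi$ is nonzero. We scale it so that it pairs integrally with $V_f^\circ\otimes V_g^\circ$.

We multiply all Heegner classes by a fixed power of $p$ that kills the torsion. By Theorem 5.1 there is a nontrivial character $\chi$ of $\Gamma$, of conductor $d$, for which the corestrictions
$$x\in H^1(K,V_f^\circ(\chi)),\qquad y\in H^1(K,V_g^\circ(\chi^{-1}))$$
of $y_f(d)$ and $y_g(d)$ are not torsion. Let $S$ be a finite set of places of $K$, stable under conjugation, which contains those dividing $Nq$ and generates the class group.

*Step 1: choice of a Frobenius element.*

Let $\Omega/K[d]$ be the extension cut out by $V_f$, $V_g$ and all $p$-power roots of $S$-units. Let $\iota$ be complex conjugation.

The representations $\mathrm{Ind}_K^{\mathbf Q}V_f(\chi)$, $\mathrm{Ind}_K^{\mathbf Q}V_g(\chi^{-1})$ and $W$ are irreducible and pairwise nonisomorphic. None of them has a nonzero vector on which an open subgroup acts trivially or by the cyclotomic character. The group $\mathrm{Gal}(\Omega/\mathbf Q)$ is an extension of a reductive $p$-adic Lie group by a Kummer group. By inflation–restriction and Lie algebra cohomology, its $H^1$ with values in each of the three representations is zero.

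Hence $x,y,\xi$ restrict to nonzero equivariant homomorphisms on $G_\Omega$. Their joint image spans the direct sum of the three representations.

For $\gamma\in G_\Omega$, the value at $(\iota\gamma)^2$ is $1+\iota$ applied to the value at $\gamma$. The $\iota$-invariants of an induced representation project onto the inducing one, and $W^{\iota=1}\ne0$. A nonzero polynomial cannot vanish on a subgroup that spans the space. So there is a $\gamma\in G_\Omega$ such that, with $\gamma'=(\iota\gamma)^2$,
$$\vartheta=\big\langle\,\xi(\gamma'),\ \iota x(\gamma')\otimes\iota y(\gamma')\,\big\rangle\neq0 .\tag{6.1}$$

Let $m=p^n$. By Chebotarev's theorem, choose a prime $\ell$ not below $S$ whose Frobenius $\mathsf F$ agrees with $\iota\gamma$ in a sufficiently large finite quotient. Then:

- $\ell$ is inert in $K$, and $\mathsf F^2$ acts trivially on $V_f^\circ/m$ and $V_g^\circ/m$.
- $m$ divides $\ell+1$ and the traces $\alpha_f,\alpha_g$ of $\mathsf F$ on $V_f,V_g$.
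- All $S$-units are $m$-th powers in $\mathbf F_{\ell^2}$.
- Replacing $\iota$ by $\mathsf F^{-1}$ and $\gamma'$ by $\mathsf F^2$ does not change (6.1) modulo $m$.

By class field theory there is a cyclic extension $K'/K$ of degree $m$ inside $K[\ell]$ which is totally ramified at $\ell$ and split at $S$. Let $G=\langle\sigma\rangle$ be its group. Write $J\subset O[G]$ for the augmentation ideal and $N_G$ for the norm element, and put $\delta=1-N_G/m$.

*Step 2: Kolyvagin's construction.*

Let $x'\in H^1(K',V_f^\circ(\chi))$ be the corestriction of $y_f(d\ell)$. The conjugates of $P_{d\ell}$ over $K[d]$ make up the Hecke translate $T_\ell P_d$. The $\ell$-isogenies leading to them all reduce to the Frobenius isogeny. As in [25], this gives
$$\mathrm{cor}_{K'/K}\,x'=\alpha_fx,\qquad x'_\ell=\frac{\ell+1}{m}\,\mathsf F^{-1}x(\mathsf F^2)\ \text{ in }\ H^1_{ur}(K'_\ell,V_f^\circ)=V_f^\circ/(\mathsf F^2-1).$$

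The class $x'-(\alpha_f/m)\,\mathrm{res}\,x$ has corestriction zero. By Shapiro's lemma it comes from a class
$$a\in H^1(K,V_f^\circ(\chi)\otimes J).$$
Since $\alpha_f=\mathsf F+\ell\mathsf F^{-1}$, we have $(\ell+1)\mathsf F^{-1}-\alpha_f=-(\mathsf F^2-1)\mathsf F^{-1}$. So the image of $a$ in $H^1(K_\ell,V_f^\circ\otimes O[G])$ is represented by the coboundary of $-\mathsf F^{-1}x(\mathsf F^2)\otimes N_G/m$.

The group $H^1(K_\ell,V_f^\circ\otimes J)$ injects into that one, because $H^0(K_\ell,V_f^\circ)=0$. Therefore
$$t_\ell\equiv\mathsf F^{-1}x(\mathsf F^2)\otimes\delta\pmod{V_f^\circ\otimes J}.\tag{6.2}$$
In the same way we obtain $b\in H^1(K,V_g^\circ(\chi^{-1})\otimes J)$. At $\ell$ it is represented by the coboundary of $\mathsf F^{-1}y(\mathsf F^2)\otimes\delta$.

*Step 3: the pairing modulo $O$.*

Let $(\ ,\ )$ be the standard bilinear form on $F[G]$. On $J\otimes F$ use the invariant form
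$$[u,u']=\big(u,(\sigma-1)^{-1}u'\big).$$
It is integral on $J\times J$, since $[u,(\sigma-1)w]=(u,w)$ for $u\in J$ and $w\in O[G]$. Also
$$[\delta,(\sigma-1)\delta]=(\delta,\delta)=1-1/m.\tag{6.3}$$

Rationally, $a$ and $b$ are the images of $y_f(d\ell)$ and $y_g(d\ell)$ under maps of $F[\mathcal G_{d\ell}]$-modules. So Theorem 4.2 gives $h(a,b)=0$.

Now compute (1.1) with $\Sigma=S\cup\{\ell\}$ and integral cocycles. The cochain $\eta$ can be taken integral, as $H^3(G_{K,\Sigma},O(1))=0$.

At $v\in S$ the Galois group acts trivially on $J$. So the local modules are direct sums of copies of $V_f^\circ(\chi)$ and $V_g^\circ(\chi^{-1})$, and the denominator of $c_v$ can be bounded independently of $\ell$ and $m$. For $v\nmid p$ it divides the exponent of the finite group $H^1(K_v,V_f^\circ(\chi))$. For $v\mid p$, fix de Rham trivializations for finitely many pairs of generators of the two groups $H^1_g$, and use bilinearity and the formulas in the proof of Lemma 1.1. Thus the places of $S$ contribute an element of $p^{-c_4}O$, with $c_4$ independent of $m$.

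At $\ell$, the cochain $c_\ell=t_\ell\cup b$ is a cocycle modulo $V^\circ_f\otimes V_g^\circ$, and as such it is killed by $m$. By (6.2) and (6.3), its value at an inertia element lifting $\sigma$ is
$$-\,m^{-1}\,\mathsf F^{-1}x(\mathsf F^2)\otimes\mathsf F^{-1}y(\mathsf F^2).$$
The class $\xi$ is unramified at $\ell$. By the formula for the tame local pairing, the term at $\ell$ is congruent modulo $O$ to $\vartheta/m$ times a unit, where we have fixed a basis of $O(1)$.

Since $h(a,b)=0$, we get $\vartheta\in p^{n-c_4}O$ for every $n$. This contradicts (6.1). So $\xi=0$, which is the first assertion.

The Euler factor at $p$ is $\det(1-p^{-s}\varphi\mid D_{cris}(W))^{-1}$. This gives the second assertion. □

**Corollary 6.2** *Let $f,g$ be as in Theorem 6.1.*

*(a) If the Euler factor at $p$ is finite at $s=0$, then*
$$\dim H^1_f(\mathbf Q,W)=0=\operatorname*{ord}_{s=1}L(s,f\times g),\qquad \dim H^1_f(\mathbf Q,V_f\otimes V_g)=1=\operatorname*{ord}_{s=0}L(s,f\times g),$$
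*as the conjecture of Bloch and Kato predicts.*

*(b) For every $p$, and every finite set $\Sigma$ of primes containing $p$ and the divisors of the levels, the map*
$$H^2(\mathbf Z[1/\Sigma],V_f\otimes V_g)\to\bigoplus_{r\in\Sigma}H^2(\mathbf Q_r,V_f\otimes V_g)$$
*is injective.*

*Proof.* (a) By Poitou–Tate duality, the two dimensions differ by
$$\dim D_{dR}(W')/\mathrm{Fil}^0-\dim (W')^{\iota=1}=3-2.$$
The completed $L$-function is finite and nonzero at $s=0$ and $s=1$. Its gamma factor $\Gamma_{\mathbf C}(s)\Gamma_{\mathbf C}(s+k-1)$ has a simple pole at $s=0$.

(b) The kernel is dual to the space of classes in $H^1(\mathbf Z[1/\Sigma],W)$ that are trivial at all $r\in\Sigma$. These classes vanish by Theorem 6.1. □

*Remark:* If $p$ does not divide the levels, the two Hecke polynomials at $p$ have the same constant term. The Euler factor then has a pole at $s=0$ exactly when $a_p(f)=a_p(g)$. At such primes we have proved only the injectivity in Theorem 6.1. Removing this exception along the same lines would require an analogue of Section 2.3 at $p$.

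## 7. An example

The space of cusp forms of weight 4 and level 17, considered in [7, Section 6], has dimension 4. Exactly one of its newforms, say $f_0$, has Atkin–Lehner eigenvalue $-1$. Call the others $f_1,f_2,f_3$. Since the level is prime, none of these forms has complex multiplication and none is a twist of another. So Theorem 6.1 applies to every pair of distinct ones.

Take first $p=17$. The local components of $f_0$ and $f_i$, $i\ne0$, are the two different unramified quadratic twists of the Steinberg representation. So the Euler factor is finite at $s=0$. Every de Rham extension of the 17-adic representation of $f_i$ by that of $f_0$ therefore splits.

Take next $p\neq17$. The forms $f_1,f_2,f_3$ have the same local component at 17. Any two of them thus have a nonzero Yoshida lifting by [7], and the eigenspace in Proposition 3.1 is not zero. The Fourier coefficients of this lifting are supported on binary forms which are anisotropic at 17, so it does not affect the coefficients belonging to $K$. For distinct $i,i'\in\{1,2,3\}$ we obtain $H^1_f(\mathbf Q,\mathrm{Hom}(V_{f_{i'}},V_{f_i}))=0$ whenever $a_p(f_i)\ne a_p(f_{i'})$.
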